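\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\bT}{\mathbf T}
\newcommand{\bS}{\mathbf S}
\newcommand{\bE}{\mathbf E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\sm}{\mathsf m}
\newcommand{\se}{\mathsf e}
\newcommand{\sk}{\mathsf k}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title[Gradient bounds for the fractional $p$-Poisson equation]{Critical Calder\'on--Zygmund estimates and Riesz potential bounds for the fractional $p$-Poisson equation}
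\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ solve $(-\Delta_p)^su=f$ with $p>1$, and put $\gamma=sp-p+1$. For all $s\in[\frac{p-1}{p},1)$ and $1<q<n/\gamma$ we prove
\[
f\in L^q_{\loc}\quad\Longrightarrow\quad|\nabla u|^{p-1}\in L^{\frac{nq}{n-\gamma q}}_{\loc},
\]
with a weak type estimate for measures. This includes the critical order $s=\frac{p-1}{p}$, below which a gradient need not exist. Above the critical order we bound $|\nabla u|^{p-1}$ pointwise by the linear Riesz potential of order $\gamma$ of the datum, again for every $p>1$.
\end{abstract}
\maketitle

\section{Introduction}
We study the gradient of local weak solutions to
\begin{equation}\label{eq}
(-\Delta_p)^su:=2\,\mathrm{p.v.}\!\int_{\R^n}\frac{|u(\cdot)-u(y)|^{p-2}(u(\cdot)-u(y))}{|\cdot-y|^{n+sp}}\,dy=\mu\quad\text{in }\Omega.
\end{equation}
Here $\Omega\subset\R^n$, $n\ge2$, is open and bounded, and $\mu$ is a signed Radon measure or a function $f$. B\"ogelein, Duzaar, Liao and Moring \cite{BDLM1} proved that $f\in L^q_{\loc}$ implies $\nabla u\in L^{(p-1)q}_{\loc}$ if $s>\frac{p-1}p$ and $q>\frac p{p-1}$. Our first theorem gives the optimal exponent in the whole range in which such a statement can hold. We put
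\[
\gamma:=sp-p+1,\qquad
\bT(u;x_o,r):=\inf_{a\in\R}\,r^\gamma\int_{\R^n}\frac{|u(y)-a|^{p-1}}{(r+|y-x_o|)^{n+sp}}\,dy .
\]
The quantity $\bT$ scales like $|\nabla u|^{p-1}$ and combines the mean oscillation of $u$ with its tail. The symbol $\nabla u$ denotes the approximate gradient, which is the weak gradient whenever $u\in W^{1,1}_{\loc}$.

\begin{theorem}\label{thm:CZ}
Let $p\in(1,\infty)$ and $s\in[\frac{p-1}p,1)$, and let $u$ be a local weak solution to \eqref{eq}. Then $\nabla u$ exists almost everywhere, and the following holds for every ball $B_{2R}=B_{2R}(x_o)\Subset\Omega$.

{\rm(i)} If $\mu=f\in L^q_{\loc}(\Omega)$ with $q>1$ and $\gamma q<n$, and if $m=\frac{nq}{n-\gamma q}$, then
\[
\bigg[\fint_{B_R}|\nabla u|^{(p-1)m}dx\bigg]^{\frac1m}\le cR^\gamma\bigg[\fint_{B_{2R}}|f|^qdx\bigg]^{\frac1q}+c\,\bT(u;x_o,R)
\]
with $c=c(n,p,s,q)$. If $(p-1)m\ge1$, then $u\in W^{1,(p-1)m}_{\loc}(\Omega)$.

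{\rm(ii)} For a general measure, with $c=c(n,p,s)$,
\[
\sup_{\lambda>0}\lambda\bigg[\frac{|B_R\cap\{|\nabla u|^{p-1}>\lambda\}|}{|B_R|}\bigg]^{\frac{n-\gamma}n}\le c\,\frac{|\mu|(B_{2R})}{R^{n-\gamma}}+c\,\bT(u;x_o,R).
\]
\end{theorem}

At the critical order $s=\frac{p-1}p$ we have $\gamma=0$. The theorem then says that $f\mapsto|\nabla u|^{p-1}$ is locally of strong type $(q,q)$ for all $1<q<\infty$ and of weak type $(1,1)$. For $p=2$ these are the mapping properties of the Riesz transform. Above the critical order there is a pointwise bound.

\begin{theorem}\label{thm:pot}
Let $p\in(1,\infty)$ and $s\in(\frac{p-1}p,1)$, and let $u$ be a local weak solution to \eqref{eq}. For almost every $x$ and every ball $B_R(x)\Subset\Omega$,
\begin{equation}\label{riesz}
|\nabla u(x)|^{p-1}\le c\,\mathbf I(x,R)+c\,\bT(u;x,R),\qquad
\mathbf I(x,R):=\int_0^R\frac{|\mu|(B_\rho(x))}{\rho^{n-\gamma}}\frac{d\rho}\rho,
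\end{equation}
with $c=c(n,p,s)$. If $\mathbf I(\cdot,R)\to0$ locally uniformly as $R\downarrow0$, then $u\in C^1(\Omega)$. This applies in particular if $\mu$ belongs locally to the Lorentz space $L^{n/\gamma,1}$.
\end{theorem}

\begin{remark}[Optimality]
If $s<\frac{p-1}p$, choose $\alpha\in(\frac{sp}{p-1},1)$ and a compactly supported $u\in C^\alpha(\R^n)$ that is not in $W^{1,1}_{\loc}(\Omega)$, such as a Weierstrass function of $x_1$ times a cut-off. Then $u\in W^{s,p}(\R^n)$, and the integral in \eqref{eq} converges absolutely to a bounded function. So the range of $s$ in Theorem~\ref{thm:CZ} cannot be enlarged.

For $\gamma>0$, the exponent $m$ is the sharp one of \cite{BDLM2}. For $\gamma=0$ and $0\ne\varphi\in C_c^\infty(\R^n)$, the function $(-\Delta_p)^s\varphi$ is bounded and decays like $|x|^{-n-sp}$. Testing with $u=\eps\varphi(\cdot/\eps)$ shows that the estimate in (i) fails for every $m>q$.
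\end{remark}

\begin{remark}[Very weak solutions]\label{rem:sola}
The estimates of Theorem~\ref{thm:CZ} and \eqref{riesz} remain true if $u$ is only a limit in $L^{p-1}_{sp}(\R^n)$ of local weak solutions whose data satisfy $\limsup_j|\mu_j|(B)\le|\mu|(\overline B)$ for all balls $B\Subset\Omega$. This is the approximation property of the SOLA of \cite{KMS}. The proof is in \S\,\ref{S:sola}.
\end{remark}

\subsection{Background on local operators}
Gradient $L^q$-estimates for the $p$-Laplacian go back to Iwaniec \cite{Iw}. Caffarelli and Peral \cite{CP} derived them from comparison and covering arguments. Duzaar and Mingione \cite{DM} bounded the gradient by Wolff potentials. Kuusi and Mingione showed that for $p\ge2$ the smaller Riesz potential suffices, and proved gradient continuity for data in $L^{n,1}$ \cite{KM1,KM2}. Theorem~\ref{thm:pot} is the fractional counterpart of these two results. Recently De Filippis, Kuusi and Mingione \cite{DKM} obtained strong and weak type estimates for $D(|Du|^{p-2}Du)$.

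\subsection{Earlier results in the fractional case}
Calder\'on--Zygmund estimates at differentiability orders below one are proved in \cite{DN,SS}. At the gradient level, the result of \cite{BDLM1} was sharpened in \cite{BDLM2}. That paper obtains the exponent of Theorem~\ref{thm:CZ}\,(i) when $\gamma>0$ and $(p-1)m>p$. H\"older continuity of the gradient is known for $p\ge2$ \cite{GJS,GJ}, and for bounded solutions of the homogeneous equation when $p<2$ and $\gamma>0$ \cite{Z}.

Gradient potential estimates for nonlocal equations with linear growth are in \cite{DKLN}. Their extension to \eqref{eq} was posed as a problem there and in \cite{DN}. Li and Zhang \cite{LZ} solved it for $p>2$ and $\gamma>0$ in terms of the Wolff potential
\[
\int_0^{2R}\bigg[\frac{|\mu|(B_\rho(x))}{\rho^{n-\gamma}}\bigg]^{\frac1{p-1}}\frac{d\rho}{\rho}.
\]
For $p>2$ this potential dominates $\mathbf I(x,R)^{1/(p-1)}$ up to a constant, and it can be infinite when $\mathbf I(x,R)$ is finite.

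To our knowledge, Theorem~\ref{thm:CZ} is new for $\gamma=0$ and every $p\neq2$, and also for $p<2$ below the range of \cite{BDLM2}. Theorem~\ref{thm:pot} is new for every $p\ne2$. We do not treat kernels with coefficients, nor a BMO estimate for $\gamma=0$ and bounded $f$.

\subsection{Strategy of the proofs}
For $\gamma=0$ there is no spare differentiability, so the interpolation argument of \cite{BDLM1} does not apply. Instead we differentiate the equation discretely, as in \cite{BL}, and integrate over all increments $h$ against $|h|^{-n-1}dh$. By convexity the resulting energy controls a telescoping sum of integrals of difference quotients, much as in martingale inequalities for uniformly convex spaces. The right-hand side becomes a truncated Riesz transform. This settles bounded data.

To reach measures, we replace $u$ by a solution with bounded datum that agrees with $u$ off a small set. The $L^1$-penalization that achieves this is the one used for local equations in \cite{DKM}. A related obstacle decomposition gave the dimension-free weak type bound for the Riesz transform in \cite{OSS}. In our setting the penalization also controls the nonlocal interaction between $u$ and its replacement. A covering argument as in \cite{CP} completes the proof. The only regularity results used for Theorem~\ref{thm:CZ} are the H\"older estimates of \cite{BLS,GL}.

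Theorem~\ref{thm:pot} follows from an exit time argument in the spirit of \cite{KM1} and a linearization around nonconstant affine functions, as in \cite{LZ,Z}. It also uses the Liouville theorem from the preprints \cite{GJS,Z}. The new ingredient is an excess that depends \emph{linearly} on $\mu$. For $p<2$ the linearized kernel is singular on a hyperplane, and the excess has to detect concentration near hyperplanes.

\subsection{Plan of the paper}
Section~\ref{S:pre} collects notation, known results and a tail estimate. Section~\ref{S:comp} contains the comparison estimates. The two theorems are proved in Sections~\ref{S:CZ} and~\ref{S:pot}.

\section{Preliminaries}\label{S:pre}
\subsection{Notation}
From now on $p>1$ and $\frac{p-1}p\le s<1$, so that $0\le\gamma<1$. We write $A\lesssim B$ for $A\le cB$, where $c$ depends only on $n,p,s$ and on explicitly fixed parameters, and $A\approx B$ for two-sided bounds. We set $\Phi(t)=|t|^{p-2}t$, $K(z)=|z|^{-n-sp}$, $\delta u=u(x)-u(y)$, $\tau_hu=u(\cdot+h)-u$, and
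\begin{gather*}
\cE(u,\varphi)=\iint_{\R^n\times\R^n}\Phi(\delta u)\,\delta\varphi\,K(x-y)\,dx\,dy,\qquad
\bS(u)=\int_{\R^n}\frac{|u|^{p-1}}{(1+|y|)^{n+sp}}\,dy,\\
\Tail(u;B_r(x))^{p-1}=r^{sp}\int_{\R^n\setminus B_r(x)}|u(y)|^{p-1}K(x-y)\,dy .
\end{gather*}
The space $L^{p-1}_{sp}(\R^n)$ and its convergence are defined by $\bS$.

\begin{definition}
A function $u\in W^{s,p}_{\loc}(\Omega)\cap L^{p-1}_{sp}(\R^n)$ is a \emph{local weak solution} to \eqref{eq} if $\cE(u,\varphi)=\int\varphi\,d\mu$ for all $\varphi\in C_c^\infty(\Omega)$.
\end{definition}

By mollification, $|\cE(u,\varphi)|\le\|\varphi\|_\infty|\mu|(U)$ for all bounded $\varphi\in W^{s,p}(\R^n)$ with compact support in an open set $U\subset\Omega$. The function $\lambda^{-\frac1{p-1}}r^{-1}(u(x_o+r\,\cdot)-a)$ solves \eqref{eq} with the measure $E\mapsto\lambda^{-1}r^{\gamma-n}\mu(x_o+rE)$. This is what we mean by \emph{rescaling}.

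\subsection{Algebraic inequalities}
Put $b(a,t)=(|a|+|t|)^{p-2}|t|$ and $\mathfrak D(a,a')=(\Phi(a)-\Phi(a'))(a-a')$. It is well known, see \cite[Lemma 2.2]{BDLM1}, that
\[
|\Phi(a+t)-\Phi(a)|\approx b(a,t),\qquad \mathfrak D(a,a')\approx\big||a|^{\frac{p-2}2}a-|a'|^{\frac{p-2}2}a'\big|^2 .
\]
Hence $\mathfrak D(a,a'')\lesssim\mathfrak D(a,a')+\mathfrak D(a',a'')$. The function $b$ increases with $|t|$, and $b(a,t+t')\lesssim b(a,t)+b(a,t')$. With $\theta:=\frac12\min\{p-1,1-\gamma\}$ and any $\eps>0$,
\begin{align}
|\Phi(a)-\Phi(a')|&\lesssim(|a|+|a'|)^{p-1-\theta}|a-a'|^\theta,\label{alg1}\\
|t|^{p-1}&\le\eps|a|^{p-1}+c_\eps b(a,t).\label{alg2}
\end{align}

\subsection{Function spaces}
Define
\[
\cN_\rho u(x)=\sup_{0<r\le\rho}r^{1-p}\fint_{B_r(x)}|u(y)-u(x)|^{p-1}dy .
\]
Averaging over $B_{|x-y|}(x)$ shows that $|\delta u|^{p-1}\lesssim|x-y|^{p-1}(\cN_\rho u(x)+\cN_\rho u(y))$ for $|x-y|\le\rho/2$. So if $\cN_\rho u$ is finite a.e.\ in an open set, then $u$ is approximately differentiable a.e.\ there by Rademacher's theorem. Fatou's lemma then gives
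\begin{equation}\label{gradN}
|\nabla u|^{p-1}\lesssim\cN_\rho u .
\end{equation}
If moreover $(\cN_\rho u)^{1/(p-1)}\in L^t_{\loc}$ with $t\ge1$, then $u\in W^{1,t}_{\loc}$ by \cite{H}.

Next, let $B$ be a ball and $\sigma'\in(\frac12,1)$. By the trace and Sobolev embeddings there is $\chi>1$ such that $H^{\sigma'}(B)$ embeds in $L^{2\chi}(B\cap P)$, uniformly over hyperplanes $P$. Fubini's theorem gives, for $|e|=1$, $1\le t\le2\chi$ and any function $\psi\ge0$ on the interval $e\cdot B$,
\begin{equation}\label{trace}
\int_B\psi(e\cdot y)|U|^t\,dy\lesssim\|\psi\|_{L^1(e\cdot B)}\|U\|_{H^{\sigma'}(B)}^t .
\end{equation}

\subsection{Known regularity results}
\begin{theorem}\label{thm:known}
{\rm(a) \cite[Theorem 1.4]{BLS}, \cite[Theorem 1.2]{GL}.} Let $w$ be a local weak solution in $\Omega$ with bounded datum $g$, and let $\alpha\in(0,1)$. Then $w\in C^\alpha_{\loc}(\Omega)$, and for concentric balls with $B_{4r}\Subset\Omega$,
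\[
r^\alpha[w]_{C^\alpha(B_{r/8})}\lesssim\|w\|_{L^\infty(B_r)}+\Tail(w;B_r)+\big(r^{sp}\|g\|_{L^\infty(B_r)}\big)^{\frac1{p-1}} .
\]

{\rm(b) \cite[Theorem 2.1]{BT}.} If $\gamma>0$ and $g=0$, the same holds for the Lipschitz seminorm, that is, with $\alpha=1$.

{\rm(c) \cite{GJS,Z}.} If $\gamma>0$, every globally Lipschitz weak solution of $(-\Delta_p)^sw=0$ in $\R^n$ is affine.

{\rm(d) \cite[Theorem 1.1]{RS}.} Let $\gamma>0$, and let $\mathcal L$ be the stable operator of order $1+\gamma$ associated with the form $(p-1)\iint|x_1-y_1|^{p-2}K(x-y)\,\delta Z\,\delta\varphi\,dx\,dy$. Bounded weak solutions of $\mathcal LZ=F$ in $B_1$ satisfy
\[
\|Z\|_{C^{1,\gamma}(B_{1/2})}\lesssim\|Z\|_{L^\infty(\R^n)}+\|F\|_{L^\infty(B_1)}.
\]
\end{theorem}
For $p\ge2$, part (c) follows by applying the $C^{1,\alpha}$-estimate \cite[Theorem 1.1]{GJS} on large balls. For $p<2$ it is proved in \cite[Section 4]{Z}. Parts (b)--(d) are needed only for Theorem~\ref{thm:pot}.

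\subsection{Tail estimate}
For $\gamma=0$, the tail of a function with linear growth can diverge logarithmically. We shall show that the equation makes this harmless. We start with an absorption lemma.

\begin{lemma}\label{lem:abs}
Let $0<a\le10$, $t>0$, $N\ge n/t$, $\alpha\in(0,1]$ and $\Lambda\ge0$. Let $w\in C(\overline{B_a})$ with $\int_{B_a}|w|^t\le c_o$. With $r_x=(a-|x|)/10$, assume that for all $x\in B_a$
\[
r_x^\alpha[w]_{C^\alpha(B_{r_x/8}(x))}\le c_o\big(\|w\|_{L^\infty(B_{r_x}(x))}+\Lambda r_x^{-N}\big).
\]
Then $W:=\sup_xr_x^N|w(x)|\le c_\eps+\eps\Lambda$ for every $\eps>0$, with $c_\eps=c(\eps,n,t,N,\alpha,c_o)$.
\end{lemma}
\begin{proof}
We have $\|w\|_{L^\infty(B_{r_x}(x))}\lesssim Wr_x^{-N}$. For $\kappa\le\frac18$, the ball $B_{\kappa r_x}(x)$ contains a point where $|w|\lesssim(\kappa r_x)^{-n/t}$. Hence $W\lesssim\kappa^{-n/t}+\kappa^\alpha(W+\Lambda)$. Now choose $\kappa$ small.
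\end{proof}

\begin{lemma}\label{lem:tail}
Let $w$ be a local weak solution in $B_8$ with datum $|g|\le1$, and suppose that
\begin{equation}\label{growth}
\fint_{B_\rho}|w|^{p-1}dx\le c_o\rho^{sp}\qquad\text{for all }\rho\ge1 .
\end{equation}
Let $\alpha<1$ be so close to $1$ that
\begin{equation}\label{alpha}
\alpha(p-1-\theta)+1>sp .
\end{equation}
Then $\|w\|_{C^\alpha(B_6)}\lesssim1$. Fix $\xi\in C_c^\infty(B_6;[0,1])$ with $\xi=1$ on $B_5$. Then $v=\xi w$ solves $(-\Delta_p)^sv=g+\tilde H$ in $B_4$, where $[\tilde H]_{C^{\alpha\theta}(B_4)}\lesssim1$. If $\gamma>0$, $g=0$ and $\bS(w)\le c_o$, then also $\|w\|_{C^{0,1}(B_5)}\lesssim1$. The constants depend on $\alpha$ and $c_o$.
\end{lemma}
\begin{proof}
Let $a\in\{5,8\}$, and let $v$ be any function with $v=w$ in $B_a$ and $|v|\le|w|$. Then $(-\Delta_p)^sv=g+H(x,w(x))$ in $B_{a-1}$, where
\[
H(x,t)=2\int_{\R^n\setminus B_a}\big[\Phi(t-v(y))-\Phi(t-w(y))\big]K(x-y)\,dy .
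\]
By \eqref{growth} and H\"older's inequality on dyadic annuli,
\[
\int_{\R^n\setminus B_a}\big(|w|^{p-1-\theta}+|y|^{-1}|w|^{p-1}\big)K(y)\,dy\lesssim1.
\]
So \eqref{alg1} gives, for $x,x'\in B_{a-1}$ and $\Theta=1+|t|+|t'|$,
\begin{equation}\label{H}
|H(x,t)-H(x',t')|\lesssim\Theta^{p-1}|x-x'|+\Theta^{p-1-\theta}|t-t'|^\theta .
\end{equation}

First take $a=8$ and $v=w\chi_{B_8}$, and put $\Lambda=1+|H(0,0)|^{1/(p-1)}$. By \eqref{H}, the datum of $v$ is at most $c(\Lambda+|w|)^{p-1}$ in $B_7$. Moreover $\Tail(v;B_r(x))\lesssim r^{-n/(p-1)}$. Theorem~\ref{thm:known}\,(a) therefore verifies the hypothesis of Lemma~\ref{lem:abs} on $B_7$, with $t=p-1$ and $N=n/t$. We obtain, for every $\eps>0$,
\[
W:=\|w\|_{L^\infty(B_{13/2})}\le c_\eps+\eps\Lambda,\qquad [w]_{C^\alpha(B_6)}\lesssim\Lambda .
\]
Now test the equation of $v$ with a fixed $\varphi\in C_c^\infty(B_1)$ of integral one. On $B_2\times B_2$ we have $|\delta w|^{p-1}\lesssim W^\theta(\Lambda|x-y|^\alpha)^{p-1-\theta}$. By \eqref{alpha} and \eqref{H},
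\[
\Lambda^{p-1}\lesssim(1+W)^{p-1}+W^\theta\Lambda^{p-1-\theta}.
\]
Hence $\Lambda\lesssim1+W$. Choosing $\eps$ small gives $\Lambda\lesssim1$, which proves the first claim. The second follows from \eqref{H} with $a=5$, and the third from Theorem~\ref{thm:known}\,(b).
\end{proof}

\section{Comparison estimates}\label{S:comp}
In this section $u$ is a local weak solution in $B_{10}$ and $\sm:=|\mu|(B_{10})<\infty$. Let $\mathcal X$ be the space of functions in $W^{s,p}(\R^n)$ that vanish outside $B_8$.

\begin{lemma}\label{lem:comp}
For each $\beta\ge0$ there is a local weak solution $w\in u+\mathcal X$ in $B_8$, with datum $|g|\le\beta$, that has the following properties. Put $\phi=u-w$, $\phi_t=\max\{-t,\min\{t,\phi\}\}$, $\mathcal C=\{\phi=0\}$ and
\[
J(x)=\int_{\R^n}|\Phi(\delta u)-\Phi(\delta w)|K(x-y)\,dy.
\]
Then, for all $t,\eps>0$,
\begin{gather}
\iint|\Phi(\delta u)-\Phi(\delta w)|\,|\delta\phi_t|\,K(x-y)\,dx\,dy\le t\sm,\label{c1}\\
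\beta|\R^n\setminus\mathcal C|+\int_{\mathcal C}J\,dx\le\sm,\label{c2}\\
\int_{B_9\setminus B_8}\int_{B_8}b\big(u(x)-w(y),\phi(y)\big)\,dy\,dx\lesssim\sm,\label{c3}\\
\int_{B_8}|\phi|^{p-1}dx\le\eps\int_{B_9}|u|^{p-1}dx+c_\eps\sm .\label{c4}
\end{gather}
\end{lemma}
\begin{proof}
On $u+\mathcal X$, minimize
\[
w\mapsto\frac1p\iint\big(|\delta w|^p-|\delta u|^p\big)K(x-y)\,dx\,dy+\beta\int|w-u|\,dx.
\]
This functional is finite, continuous, convex and coercive, so a minimizer exists. Minimality gives $|\cE(w,\psi)|\le\beta\|\psi\|_{L^1}$ for $\psi\in\mathcal X$. Hence $\cE(w,\psi)=\int g\psi$ with $|g|\le\beta$. The variation $w+t\phi$ gives $\int g\phi=\beta\int|\phi|$, so $g=\beta\sign\phi$ where $\phi\ne0$. Therefore
\[
\cE(u,\phi_t)-\cE(w,\phi_t)+\beta\int|\phi_t|\,dx=\cE(u,\phi_t)\le t\sm .
\]
The factors $\Phi(\delta u)-\Phi(\delta w)$ and $\delta\phi_t$ have the same sign, so \eqref{c1} follows.

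Divide by $t$ and let $t\downarrow0$, using Fatou's lemma. If $x\in\mathcal C$ and $y\notin\mathcal C$, then $|\delta\phi_t|/t\to1$. If $x,y\in\mathcal C$, then $\delta u=\delta w$. This proves \eqref{c2}. Restricting $x$ to $B_9\setminus B_8\subset\mathcal C$ gives \eqref{c3}, and also \eqref{c3} with $u(y)$ in place of $w(y)$. The latter and \eqref{alg2} imply \eqref{c4}.
\end{proof}

Near a nonconstant affine function, the comparison estimate becomes linear in $\sm$. Put $\sigma=\frac{1+\gamma}2$.

\begin{lemma}\label{lem:lin}
Let $\gamma>0$. Let $v$ be the function given by Lemma~\ref{lem:comp} for $\beta=0$, and let $\phi=u-v$. If $\bS(u-x_1)+\sm$ is smaller than a suitable constant depending on $n,p,s$, then $\|v\|_{C^{0,1}(B_5)}\lesssim1$ and
\begin{gather}
\int_{B_8}b(1+|v|,\phi)\,dy\lesssim\sm,\label{l1}\\
\int_{B_1}b(e\cdot y-a,\phi)\,dy\lesssim\sm\qquad\text{for }|e|=1,\ |a|\le10.\label{l2}
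\end{gather}
\end{lemma}
\begin{proof}
The Lipschitz bound follows from \eqref{c4} and Lemma~\ref{lem:tail}. The function $u$ is close to $x_1$ in measure. So for each $t\in\R$, the set of $x\in B_9\setminus B_8$ with $|u(x)-t|\approx1+|t|$ has measure $\gtrsim1$. Thus \eqref{c3} gives \eqref{l1}, which contains \eqref{l2} if $p\ge2$.

Let $p<2$ and $\sm<t<\frac14$. For $x,y\in B_4$ with $|x-y|\ge t$, the Lipschitz bound gives $b(\delta v,\delta\phi)\gtrsim|x-y|^{p-2}|\delta\phi_t|$. Also $\phi_t^2\lesssim t\,b(1,\phi)$. By \eqref{c1} and \eqref{l1},
\[
\iint_{B_4\times B_4,\ |x-y|\ge t}\frac{|\delta\phi_t|^2}{|x-y|^{n+2\sigma}}\,dx\,dy+\int_{B_4}\phi_t^2\,dx\lesssim t\sm .
\]
Let $\phi_t^*$ be the mollification of $\phi_t$ by a kernel supported in $\{t\le|z|\le2t\}$. Then
\[
\|\phi_t-\phi_t^*\|_{L^2(B_3)}^2+t^2\|\nabla\phi_t^*\|^2_{L^2(B_3)}\lesssim t^{2+\gamma}\sm,\qquad\|\phi_t^*\|^2_{H^\sigma(B_2)}\lesssim t\sm .
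\]
For the second bound we used Jensen's inequality where $|x-y|\ge t$, and the gradient bound where $|x-y|<t$.

Write $d(y)=|e\cdot y-a|$. Where $|\phi|>t$, either $|\phi_t^*|\ge t/2$ or $|\phi_t-\phi_t^*|\ge t/2$. Chebyshev's inequality and \eqref{trace} yield
\[
h(t):=\int_{B_1\cap\{|\phi|>t\}}(d+t)^{p-2}dy\lesssim(\sm/t)^\chi+t^{p-2+\gamma}\sm .
\]
Hence $\int_\sm^{1/4}h\,dt\lesssim\sm$. Moreover $\int_0^\sm h\,dt\lesssim\sm$ because $h\lesssim1$, and $\int_{1/4}^\infty h\,dt\lesssim\sm$ by \eqref{l1}. Since $b(d,\phi)\le\int_0^{|\phi|}(d+t)^{p-2}dt$, this proves \eqref{l2}.
\end{proof}

\section{Proof of Theorem \ref{thm:CZ}}\label{S:CZ}
\subsection{Bounded data}
\begin{proposition}\label{prop:bdd}
Let $w$ be a local weak solution in $B_8$ that satisfies \eqref{growth} and has datum $|g|\le\eps\le1$. Then $w\in W^{1,p}(B_2)$. For every $\kappa>0$ there is $c=c(n,p,s,c_o,\kappa)\geq1$ such that, with $A=c\,\eps^{-\kappa}$,
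\[
\int_{B_2\cap\{|\nabla w|>4A\}}|\nabla w|^pdx\lesssim\eps A .
\]
\end{proposition}
\begin{proof}
Choose $\alpha<1$ so close to $1$ that \eqref{alpha} holds and
\[
\alpha(1+\theta)\ge1+\tfrac\theta2,\qquad1-p(1-\alpha)\ge\tfrac\theta2,\qquad\tfrac2\theta(1-\alpha)\le\kappa .
\]
Let $v=\xi w$ be as in Lemma~\ref{lem:tail}, so that $\|v\|_{C^\alpha(\R^n)}\lesssim1$. Put $r_o=\frac18\eps^{2/\theta}$ and $D_zv=\tau_zv/|z|$. We fix $c$ so that $|D_zv|\le A$ whenever $|z|\ge r_o$. Let $\eta\in C_c^\infty(B_3;[0,1])$ equal $1$ on $B_{5/2}$, and put $U=\eta v$ and
\[
G(h,z)=\int\eta^p(x)\,\mathfrak D\big(\tau_zv(x+h),\tau_zv(x)\big)\,dx .
\]

\emph{Step 1: The differentiated equation.} Let $|h|\le r_o$. Test the equations of $v(\cdot+h)$ and $v$ with $\varphi=\eta^p\tau_hv$ and subtract:
\[
\iint\tau_h[\Phi(\tau_zv)]\,\tau_z\varphi\,K(z)\,dx\,dz=\int g\,\tau_{-h}\varphi\,dx+\int\tau_h\tilde H\,\varphi\,dx .
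\]
The last term is $O(|h|^{\alpha(1+\theta)})$. On the left, write
\[
\tau_z\varphi(x)=\eta^p(x)\,\tau_z\tau_hv(x)+\tau_z(\eta^p)(x)\,\tau_hv(x+z).
\]
The first summand contributes $\int G(h,z)K(z)\,dz$. By \eqref{alg1} and \eqref{alpha}, the second contributes at most
\[
c|h|^{\alpha(1+\theta)}\int\min\{|z|,1\}^{\alpha(p-1-\theta)+1}K(z)\,dz\lesssim|h|^{1+\theta/2}.
\]
The product rule also gives $\tau_{-h}\varphi=-\eta^{p-1}(\tau_hU+\tau_{-h}U)+O(|h|^{1+\alpha})$, with an error supported in $B_4$.

For $0<\varrho<r_o$, put $\mathcal RU=\int_{\varrho/4\le|h|\le r_o}\tau_hU\,|h|^{-n-1}dh$. Integrating against $|h|^{-n-1}dh$ and using $r_o^{\theta/2}\le\eps$, we find
\begin{equation}\label{b1}
\int_{\varrho/4\le|h|\le r_o}\int G(h,z)K(z)\,dz\,\frac{dh}{|h|^{n+1}}\lesssim\eps\big(\|\mathcal RU\|_{L^p}+1\big).
\end{equation}

\emph{Step 2: Telescoping.} Let $\Psi$ be the convex function with $\Psi(0)=0$ and $\Psi'(t)=\sign(t)(|t|^{p-1}-A^{p-1})_+$. It vanishes on $[-A,A]$, and $\Psi(t)\approx|t|^p$ for $|t|\ge2A$. Convexity gives
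\[
\tfrac12\Psi(a)+\tfrac12\Psi(a')-\Psi\big(\tfrac{a+a'}2\big)\le\tfrac14\big(\Psi'(a)-\Psi'(a')\big)(a-a')\le\tfrac14\mathfrak D(a,a').
\]
Put
\[
P(z)=\int\eta^p\,\Psi(D_zv)\,dx,\qquad X(\varrho)=\int_{\varrho\le|z|\le2\varrho}P(z)\frac{dz}{|z|^n}.
\]
Then $X(\varrho)<\infty$ and $X(r_o)=0$.

Let $|z|\le r_o$. Since $|D_zv|\lesssim|z|^{\alpha-1}$, translating the weight $\eta^p$ by at most $|z|$ changes $P(z)$ and $|z|^{-p}G(h,z)$ by $O(|z|^{1-p(1-\alpha)})=O(|z|^{\theta/2})$. Also $D_{2z}v$ is the mean of $D_zv$ and $D_zv(\cdot+z)$. Hence
\[
P(z)-P(2z)\le\tfrac14|z|^{-p}G(z,z)+c|z|^{\theta/2}.
\]
By the quasi-triangle inequality for $\mathfrak D$,
\[
G(z,z)\lesssim G(h,z)+G(z-h,z)+|z|^{p+\theta/2}\qquad\text{for }h\in B_{|z|/4}(z/2).
\]
Averaging over such $h$, we get
\[
P(z)-P(2z)\le c|z|^{-n-p}\int_{|z|/4\le|h|\le|z|}G(h,z)\,dh+c|z|^{\theta/2}.
\]
Integrate against $|z|^{-n}dz$ over $\varrho\le|z|\le r_o$. The left side telescopes to $X(\varrho)-X(r_o)$. Because $sp\ge p-1$, we have $|z|^{-2n-p}\le|h|^{-n-1}K(z)$ for $|h|\le|z|\le1$. So \eqref{b1} gives
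\begin{equation}\label{b2}
X(\varrho)\lesssim\eps\big(\|\mathcal RU\|_{L^p}+1\big).
\end{equation}

\emph{Step 3: Absorption.} Mollify $U$ by a kernel supported in $\{\varrho\le|z|\le2\varrho\}$, and call the result $U_\varrho$. Since $|D_zU|\le\eta|D_zv|+c\chi_{B_4}$ and $|t|^p\lesssim\Psi(t)+A^p$,
\begin{equation}\label{b3}
\|\nabla U_\varrho\|_{L^p}+\varrho^{-1}\|U-U_\varrho\|_{L^p}\lesssim X(\varrho)^{1/p}+A .
\end{equation}
Clearly $\|\mathcal R(U-U_\varrho)\|_{L^p}\lesssim\varrho^{-1}\|U-U_\varrho\|_{L^p}$. Moreover
\[
\mathcal RU_\varrho(x)=\int_0^1\int_{t\varrho/4\le|y|\le tr_o}\nabla U_\varrho(x+y)\cdot\frac y{|y|^{n+1}}\,dy\,dt .
\]
Truncated Riesz transforms are uniformly bounded on $L^p$, so $\|\mathcal RU_\varrho\|_{L^p}\lesssim\|\nabla U_\varrho\|_{L^p}$. Now \eqref{b2}, \eqref{b3} and Young's inequality give $X(\varrho)\lesssim\eps A$, uniformly in $\varrho$.

By \eqref{b3}, $U\in W^{1,p}(\R^n)$. Letting $\varrho\downarrow0$, Fatou's lemma yields
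\[
\int_{B_2}\int_{S^{n-1}}\Psi(\nabla w\cdot e)\,de\,dx\lesssim\eps A.
\]
Where $|\nabla w|>4A$, the inner integral is $\gtrsim|\nabla w|^p$. This proves the claim.
\end{proof}

\subsection{A density estimate}
Put $\omega(r)=\max\{r^{p-1},r^{sp}\}$ and
\[
\cN u(x)=\sup_{r>0}\frac1{\omega(r)}\fint_{B_r(x)}|u(y)-u(x)|^{p-1}dy\ \ge\ \cN_1u(x).
\]

\begin{proposition}\label{prop:dens}
Let $r,\eps\in(0,1]$, $\lambda,\kappa>0$ and $a\in\R$. Let $u$ be a local weak solution in $B_{10r}(x_o)$ such that
\[
\fint_{B_\rho(x_o)}|u-a|^{p-1}dx\le\lambda\,\omega(\rho)\ \text{ for all }\rho\ge r,\qquad r^{\gamma-n}|\mu|(B_{10r}(x_o))\le\eps^2\lambda .
\]
Then $|B_r(x_o)\cap\{\cN u>c\,\eps^{-\kappa}\lambda\}|\le c\,\eps r^n$ with $c=c(n,p,s,\kappa)$.
\end{proposition}
\begin{proof}
For $x\in B_r(x_o)$, the first hypothesis gives $|u(x)-a|^{p-1}\lesssim r^{p-1}(\cN_ru(x)+\lambda)$, and then $\cN u(x)\lesssim\cN_ru(x)+\lambda$. So it suffices to estimate $\cN_ru$. Rescale to $x_o=0$, $a=0$ and $r=\lambda=1$. Since $\omega(\rho r)\le r^{p-1}\rho^{sp}$ for $\rho\ge1$, the rescaled $u$ satisfies \eqref{growth}, and $\sm\le\eps^2$.

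Let $w$ be given by Lemma~\ref{lem:comp} with $\beta=\eps$. By \eqref{c4}, it satisfies \eqref{growth} too. By \eqref{c2}, outside a set of measure $2\eps$ we have $x\in\mathcal C$ and $J(x)\le1$. At such points
\[
\cN_1u(x)\le\cN_1w(x)+cJ(x)\le\cN_1w(x)+c .
\]
Integration along segments and H\"older's inequality give $\cN_1w\le[M(|\nabla w|^p\chi_{B_2})]^{(p-1)/p}$ a.e.\ in $B_1$, where $M$ is the Hardy--Littlewood maximal operator. Apply Proposition~\ref{prop:bdd} with $\kappa/(p-1)$ in place of $\kappa$. By the weak $(1,1)$ bound for $M$, the set where $M(|\nabla w|^p\chi_{B_2})>2(4A)^p$ has measure $\lesssim\eps A^{1-p}\le\eps$. The claim follows.
\end{proof}

\subsection{Estimates on super-level sets}
Cover $B_R$ by $c(n)$ cubes of diameter $R/20$ with centres $x\in B_R$, and note that $\bT(u;x,R/20)\lesssim\bT(u;x_o,R)$. After rescaling, it suffices to work on a cube $Q_o$ of diameter $1$ centred at $0$, with $u$ a solution in $B_{20}$. Put $\bT_o=\bT(u;0,1)$ and
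\[
\mathsf M(x)=\sup_{\rho>0}\rho^{\gamma-n}|\mu|(B_\rho(x)\cap B_{20}),\qquad E_\lambda=Q_o\cap\{\cN u>\lambda\}.
\]
Fix $m\ge1$, and let $\kappa=\frac1{2m}$ and $A=c\,\eps^{-\kappa}$, with $c$ from Proposition~\ref{prop:dens}. For $\lambda>c(n,p,s)\bT_o$ consider
\[
F=E_{A\lambda}\cap\{\mathsf M\le11^{-n}\eps^2\lambda\}.
\]
We claim that a dyadic subcube $Q\subset Q_o$ satisfies $|F\cap Q|\le c_1\eps|Q|$ if either $Q=Q_o$ or $Q\not\subset E_\lambda$.

We may assume that $F\cap Q\neq\emptyset$. Then the second hypothesis of Proposition~\ref{prop:dens} holds with $r=\operatorname{diam}Q$ and any centre $x_o\in Q$. For $Q=Q_o$, the first hypothesis holds with $x_o=0$, by the lower bound on $\lambda$. Otherwise it holds with $x_o\in Q\setminus E_\lambda$ and $a=u(x_o)$. This proves the claim.

Let $2^nc_1\eps<1$, and consider the maximal dyadic cubes $Q$ with $|F\cap Q|>2^nc_1\eps|Q|$. They are proper subcubes and cover $F$ up to a null set. By the claim, their parents lie in $E_\lambda$. By maximality, $|F\cap Q|\le4^nc_1\eps|Q|$. Therefore
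\[
|E_{A\lambda}|\le4^nc_1\eps|E_\lambda|+|Q_o\cap\{\mathsf M>11^{-n}\eps^2\lambda\}| .
\]
Since $\eps A^m=c^m\eps^{1/2}$, we can fix $\eps$ so that $4^nc_1\eps A^m\le\frac12$. Multiply by $\lambda^{m-1}$, integrate up to a finite level, absorb, and let that level tend to infinity. Argue in the same way with the supremum of $\lambda^m|E_\lambda|$. This gives
\[
\|\cN u\|_{L^m(Q_o)}\lesssim\|\mathsf M\|_{L^m(Q_o)}+\bT_o,\qquad
\|\cN u\|_{L^{m,\infty}(Q_o)}\lesssim\|\mathsf M\|_{L^{m,\infty}(Q_o)}+\bT_o .
\]
The fractional maximal operator maps $L^q$ to $L^{nq/(n-\gamma q)}$, and finite measures to $L^{n/(n-\gamma),\infty}$. Together with \eqref{gradN} and the sentence following it, this proves Theorem~\ref{thm:CZ}.\qed

\section{Proof of Theorem \ref{thm:pot}}\label{S:pot}
In this section $\gamma>0$, so that $\sigma=\frac{1+\gamma}2>\frac12$. Affine functions now have finite tails, and by symmetry they solve the homogeneous equation. We define the excess
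\[
\bE(\phi;r)=\sup_{|e|=1,\ |a|\le10r}r^\gamma\int_{\R^n}\frac{b(e\cdot y-a,\phi(y))}{(r+|y|)^{n+sp}}\,dy=\bE\big(r^{-1}\phi(r\,\cdot);1\big).
\]
It is subadditive up to a constant. By \eqref{alg2} and H\"older's inequality, and by the choice $a=10$,
\begin{equation}\label{E}
\bE(\phi_j;1)\to0\iff\bS(\phi_j)\to0,\quad\ \bS(\phi)\lesssim1+\bE(\phi;1),\quad\ \int_{B_9}b(1,\phi)\lesssim\bE(\phi;1).
\end{equation}
For $|t|\lesssim\rho$ and $|a|\le10\rho$ we have
\begin{equation}\label{E2}
\int_{B_\rho}b(e\cdot y-a,t)\,dy\lesssim\rho^{n+p-2}|t| .
\end{equation}

\subsection{Excess decay near a nonconstant affine function}
\begin{proposition}\label{prop:decay}
There is $c_*=c_*(n,p,s)$ such that for each $\vartheta\in(0,\frac12]$ there is $\eps_o>0$ with the following property. Let $u$ be a local weak solution in $B_{10}$, let $\ell$ be affine with $\frac12\le|\nabla\ell|\le2$, and suppose that
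\[
\se:=\bE(u-\ell;1)+\eps_o^{-1}|\mu|(B_{10})\le\eps_o .
\]
Then there is an affine $\ell'$ with $|\nabla\ell'-\nabla\ell|\le c_*\se$ and $\bE(u-\ell';\vartheta)\le c_*\vartheta^{\gamma/2}\se$.
\end{proposition}
\begin{proof}
The case $\se=0$ is trivial. Consider any sequence $u_j,\ell_j$ that satisfies the hypotheses with $\eps_o=1/j$ and $\se_j>0$. It suffices to prove the conclusion along a subsequence, with a constant depending only on $n,p,s$. Subtract constants, rotate, and divide by $|\nabla\ell_j|$. Then we may assume
\[
\ell_j=\ell=x_1,\qquad\bE(u_j-\ell;1)\lesssim\se_j\to0,\qquad\sm_j=o(\se_j).
\]
We often omit the index $j$. Let $v$ and $\phi=u-v$ be as in Lemma~\ref{lem:lin}, and put $\zeta=v-\ell$. By \eqref{E} and \eqref{c4}, $\bS(\zeta_j)\to0$. So $\zeta_j$ is uniformly Lipschitz on $B_5$ and tends to $0$ uniformly there. By \eqref{l1} and \eqref{E}, $\|\zeta\|_{L^1(B_5)}\lesssim\se$.

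\emph{Step 1: The equation for $\zeta$.} Let $\rho\in\{3,5\}$. For $x\in B_\rho$ put
\[
\sk(x,y)=K(x-y)\cdot\begin{cases}\int_0^1\Phi'(\delta\ell+t\,\delta\zeta)\,dt,&y\in B_\rho,\\[2pt]\int_0^1\Phi'(x_1-v(y)+t\zeta(x))\,dt,&y\notin B_\rho.\end{cases}
\]
For Lipschitz $\varphi$ supported in $B_{\rho-1}$, the identity $\cE(v,\varphi)-\cE(\ell,\varphi)=0$ reads
\begin{equation}\label{lineq}
\iint_{B_\rho\times B_\rho}\sk\,\delta\zeta\,\delta\varphi\,dx\,dy+2\int_{B_\rho}\int_{\R^n\setminus B_\rho}\sk\,\zeta(x)\varphi(x)\,dy\,dx=\int(F_1+F_2)\varphi\,dx,
\end{equation}
where
\begin{align*}
F_1(x)&=2\int_{\R^n\setminus B_\rho}\big[\Phi(x_1-y_1)-\Phi(x_1-u(y))\big]K(x-y)\,dy,\\
F_2(x)&=2\int_{B_8\setminus B_\rho}\big[\Phi(x_1-u(y))-\Phi(x_1-v(y))\big]K(x-y)\,dy .
\end{align*}
In $B_{\rho-1}$ we have $|F_1|\lesssim\se$, by the definition of $\bE$. Next, $\int_{-5}^5b(x_1-a,t)\,dx_1\lesssim b(1+|a|,t)$ for all $a,t\in\R$. So by \eqref{l1}, $|F_2|$ is bounded by a function of $x_1$ whose $L^1(-5,5)$-norm is $\lesssim\sm$.

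Finally, with $z=x-y$, the Lipschitz bound gives $\sk_-(z)\lesssim\sk\lesssim\sk_+(z)$ on $B_\rho\times B_\rho$. Here $\sk_-$ and $\sk_+$ are the minimum and the maximum of $|z_1|^{p-2}K(z)$ and $|z|^{p-2}K(z)$. Both are homogeneous of degree $-n-2\sigma$, positive a.e., and integrable on the unit sphere.

\emph{Step 2: Energy estimate.} Let $\xi\in C_c^\infty(B_4;[0,1])$ equal $1$ on $B_3$. Put $N=n+2$, $\eta=\xi^N$ and $U=\eta\zeta$. Test \eqref{lineq} for $\rho=5$ with $\eta^2\zeta$, and drop the nonnegative second term. We use
\begin{gather*}
\delta\zeta\,\delta(\eta^2\zeta)=|\delta U|^2-\zeta(x)\zeta(y)|\delta\eta|^2,\\
|\delta\eta|^2\lesssim(\xi(x)\xi(y))^{N-1}|z|^2+(\eta(x)+\eta(y))|z|^N .
\end{gather*}
The inequality is seen by distinguishing whether or not $\xi(x)$ and $\xi(y)$ agree within a factor $2$.

On $B_{10}$, the function $\sk_+|z|^2$ is integrable and $\sk_+|z|^N\lesssim1+|z_1|^{p-2}$. Estimating the terms with $|z|^N$ and $F_2$ by \eqref{trace}, we get
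\[
\iint_{B_5\times B_5}\sk|\delta U|^2\,dx\,dy\lesssim\int\xi^{2N-2}\zeta^2dx+\big(\|\zeta\|_{L^1(B_5)}+\se\big)\|U\|_{H^\sigma}.
\]
By Plancherel's theorem and $\sk\gtrsim\sk_-$, the left side plus $\|U\|_{L^2}^2$ controls $\|U\|_{H^\sigma}^2$. H\"older's inequality and the embedding $H^\sigma\subset L^{2+2/n}$ give
\[
\|U\|_{L^2}^2\le\int\xi^{2N-2}\zeta^2dx=\int|U|^{2-\frac2N}|\zeta|^{\frac2N}dx\lesssim\se^{\frac2N}\|U\|_{H^\sigma}^{2-\frac2N}.
\]
Young's inequality now shows that $Z_j=\zeta_j/\se_j$ satisfies
\begin{equation}\label{energy}
\|Z_j\|_{H^\sigma(B_3)}^2+\iint_{B_3\times B_3}\sk_j|\delta Z_j|^2\,dx\,dy\lesssim1 .
\end{equation}

\emph{Step 3: The limit equation.} Fix $\sigma'\in(\frac12,\sigma)$. Along a subsequence, $v_j\to\ell$ a.e., and $Z_j\to Z$ in $H^{\sigma'}(B_3)$ and a.e. Extend $Z$ by zero. Take $\rho=3$ and $\varphi\in C_c^\infty(B_2)$ in \eqref{lineq}, and divide by $\se_j$. Note that $\sk_j\to(p-1)|z_1|^{p-2}K(z)$ a.e.

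In the first term, $\sqrt{\sk_j}\,\delta Z_j$ converges weakly in $L^2$ by \eqref{energy}, and $\sqrt{\sk_j}\,\delta\varphi$ converges strongly by dominated convergence.

In the second term, the functions $\sk_jZ_j(x)/K$ converge a.e. They are bounded in $L^t$, for some $t>1$, with respect to the finite measure $K(y)\,dx\,dy$ on $B_2\times(\R^n\setminus B_3)$. For $p<2$ this follows from $\sk_j/K\lesssim|x_1-v_j(y)|^{p-2}$ and \eqref{trace}. For $p\ge2$ it follows from $\sk_j/K\lesssim1+|v_j(y)|^{p-2}$. Hence they converge in $L^1$.

On the right, $F_1/\se_j$ converges weakly$^*$ in $L^\infty(B_2)$ along a subsequence, and $F_2/\se_j\to0$ in $L^1(B_2)$. We conclude that $\mathcal LZ=F$ in $B_2$ with $\|F\|_\infty\lesssim1$.

Let $\tilde Z$ be a mollification of $Z$ at a small scale. Then $|\mathcal L\tilde Z|\lesssim1$ in $B_{3/2}$. By \eqref{trace}, $\int(1+|x_1-y_1|^{p-2})|\tilde Z(y)|\,dy\lesssim1$ for $|x_1|\le2$. So for $B_r(x)\subset B_{3/2}$ we have $|\mathcal L(\tilde Z\chi_{B_r(x)})|\lesssim r^{-n-sp}$ in $B_{r/2}(x)$. Theorem~\ref{thm:known}\,(d) gives
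\[
r\|\nabla\tilde Z\|_{L^\infty(B_{r/4}(x))}+r^{1+\gamma}[\nabla\tilde Z]_{C^\gamma(B_{r/4}(x))}\lesssim\|\tilde Z\|_{L^\infty(B_r(x))}+r^{-n-sp}.
\]
Lemma~\ref{lem:abs} bounds $\tilde Z$ on $B_{5/4}$, independently of the mollification. Consequently $\|Z\|_{C^{1,\gamma}(B_1)}\lesssim1$.

\emph{Step 4: Conclusion.} Put $\ell'=\ell+\se\,(Z(0)+\nabla Z(0)\cdot x)$. By \eqref{E2}, the region $|y|\ge1$ contributes at most
\[
c\,\vartheta^\gamma\big(\bE(u-\ell;1)+\bE(\ell-\ell';1)\big)\lesssim\vartheta^\gamma\se
\]
to $\bE(u-\ell';\vartheta)$. In $B_1$ we have
\[
u-\ell'=\phi+\se\,(Z_j-Z)+O(\se|y|^{1+\gamma}).
\]
For fixed $\vartheta$, the first summand contributes $O(\sm)=o(\se)$ by \eqref{l2}. The second is bounded and contributes $o(\se)$ by \eqref{trace}. By \eqref{E2} on dyadic balls, the third contributes at most $c\,\se\,\vartheta^\gamma\log(2/\vartheta)$. Hence $\bE(u-\ell';\vartheta)\lesssim\vartheta^{\gamma/2}\se$ for large $j$.
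\end{proof}

From now on we fix $\vartheta$ with $c_*\vartheta^{\gamma/2}\le\frac12$.

\begin{lemma}\label{lem:iter}
There is $\eps_1=\eps_1(n,p,s)>0$ with the following property. Let $u$ be a local weak solution in $B_{20}$, let $\ell$ be affine with $|\nabla\ell|=1$, let $0\le r\le1$, and suppose that
\[
\mathsf d:=\bE(u-\ell;1)+\int_r^{20}\frac{|\mu|(B_\rho)}{\rho^{n-\gamma}}\frac{d\rho}\rho\le\eps_1.
\]
Then for each $k\ge0$ with $\vartheta^k\ge r$ there is an affine $\ell_k$ such that
\[
\bE(u-\ell_k;\vartheta^k)+|\nabla\ell_k-\nabla\ell|\lesssim\mathsf d.
\]
\end{lemma}
\begin{proof}
Put $\ell_0=\ell$, $\bE_k=\bE(u-\ell_k;\vartheta^k)$ and $\sm_k=\vartheta^{k(\gamma-n)}|\mu|(B_{10\vartheta^k})$. Then $\sum_{\vartheta^k\ge r}\sm_k\lesssim\mathsf d$. As long as Proposition~\ref{prop:decay} applies at scale $\vartheta^k$, it produces $\ell_{k+1}$ with
\[
\bE_{k+1}\le\tfrac12(\bE_k+\sm_k/\eps_o),\qquad|\nabla\ell_{k+1}-\nabla\ell_k|\le c_*(\bE_k+\sm_k/\eps_o).
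\]
Summation gives $\sum_{i\le k+1}\bE_i+|\nabla\ell_{k+1}-\nabla\ell|\lesssim\mathsf d$. For small $\eps_1$, the proposition therefore applies at the next scale too.
\end{proof}

\subsection{Closeness to an affine function}
\begin{lemma}\label{lem:flat}
For every $\eps>0$ there is $M\ge20$ with the following property. Let $u$ be a local weak solution in $B_M$ with $|\mu|(B_M)\le1/M$ and $\bT(u;0,\rho)\le1$ for $1\le\rho\le M$. Then $\bS(u-\ell)\le\eps$ for some affine $\ell$ with $|\nabla\ell|\le c(n,p,s)$.
\end{lemma}
\begin{proof}
Let $u_j$ satisfy the hypotheses with $M=j$. Apply Lemma~\ref{lem:comp} with $\beta=0$ at a scale $\varrho_j\le j/10$, and call the resulting functions $v_j$. If $\varrho_j\to\infty$ slowly enough, \eqref{c4} gives $\int|u_j-v_j|^{p-1}dx\to0$. In particular $\bT(v_j;0,\varrho_j)\lesssim1$.

Subtract constants so that $v_j(0)=0$. Lemma~\ref{lem:tail} at scale $\varrho_j$ gives
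\[
|\nabla v_j|\lesssim1\ \text{ in }B_{\varrho_j},\qquad\int_{|y|>\rho}|v_j|^{p-1}K(y)\,dy\lesssim\rho^{-\gamma}\ \text{ for }1\le\rho\le\varrho_j .
\]
So a subsequence converges locally uniformly and in $L^{p-1}_{sp}$ to a globally Lipschitz function $\ell$. By dominated convergence, $\ell$ solves the homogeneous equation in $\R^n$. By Theorem~\ref{thm:known}\,(c) it is affine, and $\bS(u_j-\ell)\to0$. The lemma follows by contradiction.
\end{proof}

\subsection{Exit time argument}
Fix $B_R(x)\Subset\Omega$ and write $\bT(\rho)=\bT(u;x,\rho)$. We claim that for $0<r\le R$,
\begin{equation}\label{main}
\bT(r)\lesssim\lambda:=\bT(R)+\int_r^R\frac{|\mu|(B_\rho(x))}{\rho^{n-\gamma}}\frac{d\rho}\rho .
\end{equation}
The function $\bT$ is continuous, and $\bT(\rho')\le(\rho/\rho')^{n+p-1}\bT(\rho)$ for $\rho'\le\rho$. We may assume $\lambda>0$. Let $L>1$ be a large constant, and suppose $\bT(r)>L\lambda$, since otherwise we are done. Let $r_*\in(r,R)$ be the largest radius with $\bT(r_*)=L\lambda$. Rescale so that $x=0$, $r_*=1$ and $L\lambda=1$. Then
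\[
\bT(1)=1,\qquad\bT\le1\text{ on }[1,R],\qquad R^{n+p-1}\ge L,\qquad\int_r^R\frac{|\mu|(B_\rho)}{\rho^{n-\gamma}}\frac{d\rho}\rho\le\frac1L .
\]
Given $\eps>0$, Lemma~\ref{lem:flat} applies once $L$ is large enough. It gives $\ell$ with $\bS(u-\ell)\le\eps$ and $|\nabla\ell|\lesssim1$. Since $1=\bT(1)\lesssim\eps+|\nabla\ell|^{p-1}$, we have $|\nabla\ell|\approx1$ for small $\eps$.

By \eqref{E}, we can fix $\eps$ and then $L$, depending only on $n,p,s$, so that Lemma~\ref{lem:iter} applies to $u/|\nabla\ell|$. Using \eqref{E} once more, we get $\bT(\vartheta^k)\lesssim1$ whenever $\vartheta^k\ge r$. Hence $\bT(r)\lesssim1=L\lambda$, which proves \eqref{main}.

Now let $\lambda_o=\bT(R)+\mathbf I(x,R)$ be finite. By \eqref{main} there are constants $a_r$ with
\[
\fint_{B_r(x)}|u-a_r|^{p-1}dy\lesssim\lambda_or^{p-1}\qquad\text{for }0<r\le R.
\]
Consequently $|a_r-a_{r/2}|\lesssim\lambda_o^{1/(p-1)}r$. If $u$ is approximately continuous at $x$, then $a_r\to u(x)$, and summation gives $\cN_Ru(x)\lesssim\lambda_o$. By \eqref{gradN}, this proves \eqref{riesz}.

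\subsection{Continuity of the gradient}
Assume that $\mathbf I(\cdot,R)\to0$ locally uniformly. By the above, $\bT(u;x,r)$ is bounded for small $r$, locally uniformly in $x$, and $u$ is locally Lipschitz. Below, $o(1)$ refers to $r\downarrow0$ and is locally uniform in $x_o$.

Lemma~\ref{lem:flat} gives an affine $\ell=\ell_{x_o,r}$ with bounded slope such that
\[
\bS\big(r^{-1}(u-\ell)(x+r\,\cdot)\big)=o(1)
\]
for $x=x_o$, and hence for all $x\in B_r(x_o)$. Fix $\eps>0$.

If $|\nabla\ell|\le\eps$, then $\bT(u;x,r)\lesssim\eps^{p-1}+o(1)$. So \eqref{riesz} gives $|\nabla u|\lesssim\eps+o(1)$ a.e.\ in $B_r(x_o)$.

If $|\nabla\ell|>\eps$, apply Lemma~\ref{lem:iter}, with lower limit $0$, to $u/|\nabla\ell|$ at scale $r$. As centre take any point $x\in B_r(x_o)$ where $u$ is differentiable. Letting $k\to\infty$ gives $|\nabla u(x)-\nabla\ell|=o(1)$.

Thus the essential oscillation of $\nabla u$ on $B_r(x_o)$ tends to zero locally uniformly, and $u\in C^1(\Omega)$. Finally, let $f\in L^{n/\gamma,1}$, and let $f^{**}$ be its maximal rearrangement. Then $\mathbf I(x,R)\lesssim\int_0^{|B_R|}t^{\gamma/n-1}f^{**}(t)\,dt$, which tends to zero uniformly in $x$. This completes the proof of Theorem~\ref{thm:pot}.\qed

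\subsection{Limits of weak solutions}\label{S:sola}
It remains to justify Remark~\ref{rem:sola}. The estimates were deduced from Proposition~\ref{prop:dens} and \eqref{main} without further use of the equation. So it suffices to pass to the limit in these two statements.

Let $u_j\to u$ in $L^{p-1}_{sp}$ and a.e. Suppose $u$ satisfies the hypotheses of Proposition~\ref{prop:dens} with $B_{11r}$ in place of $B_{10r}$. Then, for large $j$, $u_j$ satisfies the original hypotheses with $2\lambda$ in place of $\lambda$. The conclusion passes to $u$ because $\cN u\le\liminf_j\cN u_j$ a.e.

In \eqref{main}, the quantities $\bT$ converge. The integral extends only over $[r,R]$, so its upper limit is controlled by the reverse Fatou lemma.

\end{document}
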